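\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\newenvironment{roster}
 {\begin{enumerate}[font=\upshape,label=(\roman*)]}
 {\end{enumerate}}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Claim}[Theorem]{Claim}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\HH{\mathbb H}
\def\cO{\mathcal O}
\def\cB{\mathcal B}
\def\bI{\mathtt i}
\def\eps{\varepsilon}
\def\SL{\mathrm{SL}}
\def\PSL{\mathrm{PSL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\arsinh}{arsinh}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

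\begin{document}
\title{Lissajous braids and type-preserving representations of 2-bridge knot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Motions of $N$ points on Lissajous curves represent the group of the
2-bridge knot of slope $q/N$ in the $N$-strand braid group. For every odd
$q\ge3$ and every sufficiently large prime $N$, we prove that this
representation is type-preserving: an element gives a pseudo-Anosov braid
exactly when it is loxodromic. Hence infinitely many commensurability
classes of finite-volume hyperbolic 3-manifolds have type-preserving
representations in mapping class groups. Kent and Leininger, who asked which
hyperbolic manifolds have this property, had found one class, that of the
figure-eight knot.
\end{abstract}
\maketitle

\section{Introduction}

Let $N$ and $q$ be coprime odd integers with $0<q<N$, and consider the $N$
points
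\begin{equation}\label{points}
p_k(x,y)=\cos\frac{\pi(x+2k)}{N}+\bI\,\cos\frac{\pi(y+2kq)}{N}
\qquad(k\in\Z/N\Z,\ \bI=\sqrt{-1})
\end{equation}
depending on two real parameters. Suppose that $(x,y)$ travels along a line
with velocity $(\mu,\nu)\in\Z^2$, where $\mu$ is prime to $N$ and
$\nu\equiv q\mu$ mod $N$. Then the points follow one another at equal
intervals of time on a single Lissajous curve, and they trace out a braid
unless they collide. Kin, Nakamura and Ogawa \cite{KNO23} studied such braids
for $N=3$ in two steps. They read the braid off a palindromic sequence of
signs given by a floor function, and they showed it to be pseudo-Anosov by
passing to a matrix in $\PSL_2(\Z)$. In this article we extend both steps to
more strands and apply them to a question on hyperbolic 3-manifolds.

A representation of a hyperbolic manifold group in a mapping class group is
\emph{type-preserving} if the elements with pseudo-Anosov image are exactly
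the loxodromic ones. Kent and Leininger \cite{KL24} represented the
figure-eight knot group in this way on the thrice-punctured torus. They asked:
\begin{quote}
\emph{Which hyperbolic $n$-manifold groups admit type-preserving
representations into mapping class groups?}
\end{quote}
They trace a variant of the question to Reid \cite[Question 4.10]{Re06}. The
difficulty lies in the condition on types, since hyperbolic 3-manifold groups
do embed in mapping class groups by work of Bridson \cite{Br13}. As far as we
know, all previous finite-volume examples of dimension at least three are
commensurable with the figure-eight knot complement.

To describe the new examples, put
\begin{equation}\label{signs}
\eps_i=(-1)^{\lfloor iq/N\rfloor}\quad(1\le i\le N-1),\qquad
w=a^{\eps_1}b^{\eps_2}\cdots a^{\eps_{N-2}}b^{\eps_{N-1}}.
\end{equation}
The 2-bridge knot $K(q/N)$ has the group $G=\langle a,b\mid wa=bw\rangle$,
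and it is hyperbolic when $q\ge3$. In the braid group $B_N$, with Artin
generators $\sigma_i$, set
\begin{equation}\label{alphabeta}
\alpha=\sigma_1^{\eps_1}\sigma_3^{\eps_3}\cdots\sigma_{N-2}^{\eps_{N-2}},
\qquad
\beta=\sigma_2^{\eps_2}\sigma_4^{\eps_4}\cdots\sigma_{N-1}^{\eps_{N-1}}.
\end{equation}
The motion of the points \eqref{points} will show that $a\mapsto\alpha$,
$b\mapsto\beta$ defines a homomorphism $\varphi:G\to B_N$. We call it the
\emph{Lissajous representation}. The quotient $\cB_N$ of $B_N$ by its center
is regarded as a group of mapping classes of the sphere with $N+1$ punctures.

\begin{Theorem}\label{main}
For every odd $q\ge3$ there is a constant $N_0(q)$ such that the following
hold for all primes $N\ge N_0(q)$.
\begin{roster}
\item The Lissajous representation of the group of $K(q/N)$ in $\cB_N$ is
faithful and type-preserving.
\item So is its lift, by the double branched cover, to the mapping class
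group of the closed surface of genus $(N-1)/2$.
\end{roster}
\end{Theorem}

\begin{Corollary}\label{classes}
There are infinitely many pairwise incommensurable hyperbolic knot
complements whose groups have faithful type-preserving representations, both
in the groups $\cB_N$ and in mapping class groups of closed surfaces. They can
be chosen non-arithmetic and with volumes tending to infinity.
\end{Corollary}

This settles the question of Kent and Leininger for an infinite family of
manifolds. We do not obtain a classification. In particular, closed manifolds
are not treated, and $N_0(q)$ is not computed.

Theorem \ref{main} combines two independent results. Let $R(z)\in\Z[z]$ be
the \emph{Riley polynomial} \cite{Ri72}, the upper left entry of $w$ after the
substitution
\begin{equation}\label{riley}
a\mapsto\mat1101,\qquad b\mapsto\mat10z1 .
\end{equation}
Put $\cO=\Z[z]/(R)$. Then \eqref{riley} defines $\rho:G\to\SL_2(\cO)$, and
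each root $\zeta$ of $R$ gives $\rho_\zeta:G\to\SL_2(\C)$. For $q\ge3$, one
root $\zeta_0$ gives the holonomy of the knot complement. We write
$\ell_\zeta(g)$ for the translation length of $\rho_\zeta(g)$ on $\HH^3$.

\begin{Theorem}\label{criterion}
Let $N$ be prime and let $g\in G$. If $\varphi(g)$ is not pseudo-Anosov, then
$\tr\rho(g^m)$ lies in the subring $\Z\subset\cO$ for some $m\ge1$. In
particular, $\ell_\zeta(g)$ is the same for all roots $\zeta$ of $R$.
\end{Theorem}

\begin{Theorem}\label{domination}
Fix an odd $q\ge3$. For all sufficiently large odd $N$ prime to $q$, the
polynomial $R$ has a real root $\zeta_1$ such that
$\ell_{\zeta_1}(g)<\ell_{\zeta_0}(g)$ for every loxodromic $g\in G$.
\end{Theorem}

In \S2 we compute the crossings of the points \eqref{points} and construct
$\varphi$. In \S3 we identify the action of $G$ on the homology of the double
cover with $\rho$, and prove Theorem \ref{criterion} by reduction modulo 2.
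In \S4 we prove Theorem \ref{domination} by hyperbolic Dehn filling and
deduce the main results.

\medskip
Throughout, $n=(N-1)/2$, and $d$ denotes the distance in $\HH^3$.

\section{Lissajous motions of $N$ points}

\subsection{2-bridge knots}\label{review}
We follow the description in \cite[\S\S2--3]{LS12}. The \emph{Conway sphere}
is the quotient of $\R^2\setminus\Z^2$ by the group generated by the half
turns about lattice points. Its essential simple loops are labelled by their
slopes. The knot $K(q/N)$ is the sum of an upper rational tangle of slope
$\infty$ and a lower one of slope $q/N$. The exterior of the upper tangle has
a free fundamental group on two meridians $a,b$. In this group the loop of
slope $0$ represents $ab$, and the loop of slope $q/N$ gives the relation
$wa=bw$. (Our letters $a,b$ are those of \cite{LS12} interchanged.) For
$q\ge3$ the knot is prime, alternating and not a torus knot, hence hyperbolic
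\cite{Me84}.

Since $q$ is odd, the signs \eqref{signs} are palindromic:
\begin{equation}\label{palindrome}
\eps_{N-i}=(-1)^{q-1-\lfloor iq/N\rfloor}=\eps_i .
\end{equation}
Note also that $\eps_i=\sgn\sin(\pi iq/N)$.

\subsection{Computing the crossings}
If $x\notin\Z$, the points \eqref{points} have distinct real parts. If
$y\notin\Z$, they have distinct imaginary parts. We draw braid diagrams by
projecting to the real axis and number the positions from right to left. The
generator $\sigma_i$ is the counterclockwise exchange of the positions $i$
and $i+1$. Put $\gamma_m=\alpha$ for odd $m$ and $\gamma_m=\beta$ for even
$m$.

\begin{Proposition}[Crossing formula]\label{crossing}
Let $m\in\Z$ and $y\notin\Z$. As $x$ increases from $m-\frac12$ to
$m+\frac12$, the points \eqref{points} trace out the braid $\gamma_m^{\,e}$,
where $e=\sgn\sin\bigl(\pi(qm-y)/N\bigr)$.
\end{Proposition}

\begin{proof}
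Crossings occur only at $x=m$. As $k$ varies, $m+2k$ runs once through the
residues mod $2N$ that have the parity of $m$. So there is one crossing for
each $i\equiv m$ mod $2$ with $1\le i\le N-1$. It involves the points $p_k$
and $p_{k'}$ given by
\[
m+2k\equiv i,\qquad m+2k'\equiv-i\pmod{2N}.
\]
The point $p_k$ moves from position $i$ to position $i+1$, and $p_{k'}$ moves
the other way. The difference of their imaginary parts is
\[
\cos\frac{\pi(y-qm+qi)}{N}-\cos\frac{\pi(y-qm-qi)}{N}
=2\sin\frac{\pi(qm-y)}{N}\,\sin\frac{\pi iq}{N}.
\]
Its sign is $e\eps_i$, so the crossing is $\sigma_i^{e\eps_i}$. These
crossings commute with each other, and their product is $\gamma_m^{\,e}$.
\end{proof}

\begin{Proposition}\label{relation}
The assignment $a\mapsto\alpha$, $b\mapsto\beta$ defines a homomorphism
$\varphi:G\to B_N$.
\end{Proposition}

\begin{proof}
Fix $y=\frac12$ and let $x$ run from $\frac12$ to $2N+\frac12$. The motion is
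closed, and the imaginary parts stay distinct, so its braid is trivial. By
Proposition \ref{crossing},
\[
\gamma_1^{e_1}\gamma_2^{e_2}\cdots\gamma_{2N}^{e_{2N}}=1,
\qquad e_m=\sgn\sin\frac{\pi(qm-\frac12)}{N}.
\]
Here $e_i=\eps_i$ for $1\le i\le N-1$ and $e_N=1$. Also $e_{N+m}=-e_m$
because $q$ is odd. The first $N-1$ factors therefore form the word
$W=w(\alpha,\beta)$, the $N$-th factor is $\alpha$, and the last is
$\beta^{-1}$. By \eqref{palindrome}, the remaining factors are
$\gamma_{N+i}^{-\eps_i}=\gamma_{N-i}^{-\eps_{N-i}}$ for $i=1,\dots,N-1$, and
their product is $W^{-1}$. Thus $W\alpha W^{-1}\beta^{-1}=1$.
\end{proof}

\begin{Example}
For $(N,q)=(3,1)$ we have $\alpha=\sigma_1$ and $\beta=\sigma_2$, and
$\varphi$ is the usual isomorphism of the trefoil group with $B_3$. For
$(N,q)=(11,3)$ we have
\[
\alpha=\sigma_1\sigma_3\sigma_5^{-1}\sigma_7^{-1}\sigma_9,\qquad
\beta=\sigma_2\sigma_4^{-1}\sigma_6^{-1}\sigma_8\sigma_{10}.
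\]
\end{Example}

\begin{Remark}
The braids \eqref{alphabeta} are due to Soret and Ville
\cite[Main Theorem]{SV20}, who express the braids of Lissajous-toric knots as
words in them. Proposition \ref{crossing} is a form of their computation.
Proposition \ref{relation} applies it to a Lissajous curve that has collapsed
in one direction, with the palindromic symmetry used as in
\cite[\S2.4]{KNO23}.
\end{Remark}

\section{Homology of the double cover}

\subsection{The Riley polynomial}\label{homology}
Let $\Sigma$ be the double cover of a disk branched over $N$ marked points.
It has genus $n$ and one boundary circle. We recall the standard action of
$B_N$ on $H=H_1(\Sigma;\Z)$ (cf.\ \cite{AC79}, \cite[\S9.4]{FM12}). The arcs
joining consecutive marked points lift to a chain of curves, whose classes
$c_1,\dots,c_{N-1}$ form a basis of $H$. The generator $\sigma_i$ lifts to the
Dehn twist about the $i$-th curve. With suitable orientations,
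\begin{equation}\label{twist}
\sigma_ic_{i-1}=c_{i-1}+c_i,\qquad \sigma_ic_{i+1}=c_{i+1}-c_i,\qquad
\sigma_ic_j=c_j\quad(|i-j|\ne1).
\end{equation}
For $N=3$ this is the representation in $\SL_2(\Z)$ that underlies
\cite{KNO23}. For larger $N$, the group $G$ still acts by $2\times2$ matrices,
over a larger ring.

\begin{Proposition}\label{module}
There is an isomorphism $H\cong\cO^2$ under which $\varphi(g)$ acts as
$\rho(g)$ for every $g\in G$. The ring $\cO$ has the $\Z$-basis
$1,z,\dots,z^{n-1}$.
\end{Proposition}

\begin{proof}
Let $H_1$ and $H_0$ be the spans of the $c_j$ with $j$ odd and $j$ even,
respectively. Consider the map
\[
c_j\longmapsto\eps_{j+1}c_{j+1}-\eps_{j-1}c_{j-1},
\]
where terms with index $0$ or $N$ are omitted. Denote its two restrictions by
$A:H_0\to H_1$ and $B:H_1\to H_0$. By \eqref{twist}, $\alpha$ fixes $H_1$
pointwise and sends $v\in H_0$ to $v+Av$. Likewise $\beta$ fixes $H_0$
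pointwise and sends $u\in H_1$ to $u+Bu$. The matrix of $A$ is triangular
with diagonal entries $\pm1$, so $A$ is invertible over $\Z$. Identify
$H_1\oplus H_1$ with $H$ by $(u,v)\mapsto u+A^{-1}v$. Then
\[
\alpha=\mat1101,\qquad\beta=\mat10Z1,\qquad Z=AB\in\mathrm{End}(H_1).
\]

For odd $j<N-2$, the vector $Zc_j$ is $\pm c_{j+2}$ plus a combination of
$c_j$ and $c_{j-2}$. Hence $c_1,Zc_1,\dots,Z^{n-1}c_1$ is a basis of $H_1$.
It follows that $H_1\cong\Z[z]/(f)$, with $Z$ acting as $z$, where $f$ is the
characteristic polynomial of $Z$.

By Proposition \ref{relation}, the matrices \eqref{riley} satisfy $wa=bw$
modulo $f$. Comparing the upper right entries gives $R\equiv0$ mod $f$.
Finally, $w$ is a product of $n$ matrices of the form
$\mat{1+\eps\eps'z}{\eps}{\eps'z}{1}$ with $\eps,\eps'=\pm1$. So $R$ has
degree $n$ and leading coefficient $\pm1$, and therefore $R=\pm f$.
\end{proof}

\begin{Corollary}\label{faithful}
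For $q\ge3$, the group $G$ acts faithfully on $H$, and the homomorphism
$G\to\cB_N$ is injective.
\end{Corollary}

\begin{proof}
The holonomy sends $a$ and $b$ to parabolic elements with different fixed
points. After conjugation, these are given by \eqref{riley} with some value
$z=\zeta_0$. Then $waw^{-1}=\pm b$ in $\SL_2(\C)$, and the trace shows that
the sign is $+$. Hence $R(\zeta_0)=0$ and the holonomy is $\rho_{\zeta_0}$.
So $\rho$ is faithful. The second assertion follows because $G$ has trivial
center.
\end{proof}

\begin{Example}
For the figure-eight knot, $(N,q)=(5,3)$ and the signs are $(+,-,-,+)$. We
find $Zc_1=c_1+c_3$ and $Zc_3=-c_1$. This gives the familiar polynomial
$R=z^2-z+1$.
\end{Example}

\subsection{Reduction modulo 2}
Let $E$ be the space of $\F_2$-valued functions with sum zero on the set of
marked points. Sending $c_i$ to the indicator function of $\{i,i+1\}$
identifies $H/2H$ with $E$. By \eqref{twist}, a braid acts on $E$ through its
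permutation of the points. For a set $S$ of marked points, let $E_S\subset E$
consist of the functions supported in $S$.

\begin{Lemma}\label{circulant}
Let $N$ be an odd prime, and let $\theta$ be an endomorphism of $E$ that
commutes with an $N$-cycle. If $\theta(E_S)\subset E_S$ for a set $S$ with
$2\le|S|\le N-1$, then $\theta$ is zero or the identity.
\end{Lemma}

\begin{proof}
Label the points by $\Z/N\Z$ so that the cycle is translation by $1$. As $N$
is odd, the space of all functions is the direct sum of $E$ and the
constants. Extend $\theta$ by zero on the constants. It then commutes with
translations, so it is convolution with a function $P:\Z/N\Z\to\F_2$.

Call a set $T$ \emph{admissible} if, for each $x\notin T$, the value $P(x-i)$
is independent of $i\in T$. Applying $\theta$ to the indicator functions of
pairs in $S$ shows that $S$ is admissible. Translates of admissible sets are
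admissible. So is the union of two admissible sets that meet.

Take $T$ maximal among the proper admissible subsets containing $S$, and let
$T'$ be its complement. Let $r$ be a nonzero difference of two elements of
$T$. Then $T+r$ meets $T$, and $T+r\ne T$ because $N$ is prime. By
maximality, $T\cup(T+r)$ is everything, that is, $T'\cap(T'+r)=\emptyset$.
Consequently the sums $t+t'$ with $t\in T$ and $t'\in T'$ are all distinct,
and
\[
|T|\,|T'|\le N=|T|+|T'| .
\]
Since $|T|\ge2$ and $N\ne4$, this forces $|T'|=1$. Admissibility of $T$ now
says that $P$ is constant on the nonzero residues. Convolution with a constant
function vanishes on $E$, so $\theta$ acts on $E$ as a scalar.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Suppose that $\varphi(g)$ is periodic or reducible in $\cB_N$. Then some
$\varphi(g^m)$ with $m\ge1$ preserves the isotopy class of a simple closed
curve that encloses a set $S$ of marked points with $2\le|S|\le N-1$. Let
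$V\subset H$ be the image of the first homology of the part of $\Sigma$ lying
over the enclosed disk. It is invariant under $\varphi(g^{\pm m})$.

The curve is the image, under some braid $h$, of the round curve about the
first $|S|$ points. Hence
\[
V=h\,(\Z c_1+\dots+\Z c_{|S|-1}).
\]
In particular, $V$ is a direct summand of $H$, and its image in $H/2H$ is
$E_S$.

Put $t=\tr\rho(g^m)\in\cO$. The identity
$\rho(g^m)+\rho(g^{-m})=t\cdot I$ and Proposition \ref{module} give
$tV\subset V$. Assume that $t\notin\Z$. Then we can write
\[
t=t_0+e\,t',\qquad t_0\in\Z,\quad e\ge1,
\]
where $t'$ is a combination of $z,\dots,z^{n-1}$ with coprime integer
coefficients. We have $et'V\subset V$. Since $V$ is a direct summand,
$t'V\subset V$.

Let $\theta$ be multiplication by $t'$ on $E=(\cO/2\cO)^2$. It preserves $E_S$
and commutes with the action of $G$. The permutation of $\alpha\beta$ is a
product of all the adjacent transpositions, each taken once, so it is an
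$N$-cycle. By Lemma \ref{circulant}, $t'$ is congruent to $0$ or $1$ modulo
$2\cO$. This contradicts the choice of $t'$, so $t\in\Z$.

The matrices $\rho_\zeta(g^m)$ thus have the same trace for all roots $\zeta$.
The trace determines the translation length $m\,\ell_\zeta(g)$, which proves
the last assertion.
\end{proof}

\section{Comparison of translation lengths}

In this section $q\ge3$ is a fixed odd integer. We write $G_N$ for the group
of $K(q/N)$.

\subsection{A small real root}

\begin{Lemma}\label{root}
For large $N$, the polynomial $R$ has a root $\zeta_1=-s^2$ with
$0<s<2\pi q/N$.
\end{Lemma}

\begin{proof}
For $z=-s^2$ with $s>0$, a diagonal conjugation turns \eqref{riley} into
\begin{equation}\label{small}
a\mapsto\mat1s01,\qquad b\mapsto\mat10{-s}1,
\end{equation}
without changing the upper left entry of $w$. Let $s\le2\pi q/N$ and put
$J=\mat01{-1}0$. The implied constants below depend only on $q$.

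Split $w$ into its $n$ factors $a^{\eps}b^{\eps'}$. Such a factor equals
$\exp\bigl(\frac s2(\eps+\eps')J\bigr)$ up to an error $O(s^2)$ if
$\eps=\eps'$, and up to an error $O(s)$ otherwise. The sequence $(\eps_i)$
consists of $q$ blocks of alternating sign, each of length $N/q+O(1)$. So the
second case occurs fewer than $q$ times, and $\sum\eps_i=N/q+O(1)$ because $q$
is odd. Each factor has norm $1+O(1/N)$, so all partial products are bounded.
Replacing the factors one at a time, we obtain
\[
w=\exp\Bigl(\frac{sN}{2q}J\Bigr)+O\Bigl(\frac1N\Bigr),\qquad
R(-s^2)=\cos\frac{sN}{2q}+O\Bigl(\frac1N\Bigr).
\]
For large $N$ this is negative at $s=2\pi q/N$, while $R(0)=1$.
\end{proof}

Let $\tau:G_N\to\SL_2(\R)$ be the conjugate \eqref{small} of
$\rho_{\zeta_1}$. It acts on the upper half plane $\HH^2\subset\HH^3$. The
matrix $\tau(ab)$ has trace $2-s^2$. It is elliptic, and its unique fixed
point in $\HH^2$ is
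\[
o'=\frac s2+\bI\sqrt{1-\frac{s^2}4}.
\]
For $g\in G_N$, put $|g|_\tau=d(o',\tau(g)o')$. This function is subadditive
and invariant under inversion, and
\begin{equation}\label{tiny}
|a|_\tau=|b|_\tau=O(s),\qquad
|g|_\tau=0\quad\text{if $g$ commutes with $ab$}.
\end{equation}

\subsection{Drilling a twist region}
There are finitely many residue classes mod $2q$. It therefore suffices to
prove Theorem \ref{domination} for $N=N_1+2qj$ with $j\to\infty$, where
$N_1>2q$ is a fixed odd integer prime to $q$.

\begin{Lemma}\label{drill}
There is a finite-volume hyperbolic 3-manifold $X$ with two cusps that has
the following properties.
\begin{roster}
\item The group $\Pi=\pi_1(X)$ contains elements $a,b$ and peripheral
subgroups $P_K\ni a$ and $P_C\ni ab$, one for each cusp. It is generated by
$a$, $b$ and $P_C$.
\item The complements of the knots $K(q/N)$ are Dehn fillings of the cusp of
$P_C$ along distinct slopes. The quotient map $\pi_N:\Pi\to G_N$ sends $a,b$
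to $a,b$.
\end{roster}
\end{Lemma}

\begin{proof}
Let $C$ be the loop of slope $0$ on the Conway sphere of $K(q/N_1)$, pushed
slightly into the exterior $Y$ of the upper tangle. Put
$X=S^3\setminus(K(q/N_1)\cup C)$. The continued fraction of $q/N_1$ gives the
standard reduced alternating diagram of the knot, and $C$ encircles the two
strands of its first twist region. The link is thus an augmentation of a prime
alternating knot that is not a torus knot. Such links are hyperbolic by
Adams \cite{Ad86}.

The complement of a tubular neighborhood of $C$ in $Y$ is obtained by gluing
a thickened torus to a smaller copy $Y'$ of $Y$ along an annulus. The core of
the annulus represents $ab$ (see \S\ref{review}). So the fundamental group is
generated by $a,b\in\pi_1(Y')$ and by the group $P_C\ni ab$ of the torus.
Adding the exterior of the lower tangle amounts to attaching a 2-handle. This
proves (i).

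Surgery on $C$ with coefficient $\pm1/j$, in the framing of the Conway sphere,
leaves $Y'$ unchanged. It changes the gluing of the lower tangle by $j$ Dehn
twists about the loop of slope $0$. This twist lifts to the shear
$(x,y)\mapsto(x\pm2y,y)$ of $\R^2$. For the appropriate sign, the slope
$q/N_1$ becomes $q/(N_1+2qj)$. This proves (ii).
\end{proof}

By (i) and \eqref{tiny}, for each fixed $u\in\Pi$ we have
\begin{equation}\label{tinyPi}
|\pi_N(u)|_\tau=O(s)\qquad(N\to\infty).
\end{equation}

We now regard $\Pi$ and $G_N$ as subgroups of $\PSL_2(\C)$ through their
holonomies. We use Thurston's hyperbolic Dehn surgery theorem
(\cite[Chapters 5, 6]{Th80}, \cite[Chapter E]{BP92}) in the following form.
The volumes of $\HH^3/G_N$ are bounded. After suitable conjugations,
$\pi_N(u)\to u$ for every $u\in\Pi$, and $G_N$ converges geometrically to
$\Pi$.

Fix $o\in\HH^3$, and let $F_r=\{u\in\Pi\mid d(o,uo)\le r\}$, a finite set. For
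each $r$ and all large $N$,
\begin{equation}\label{ball}
\{g\in G_N\mid d(o,go)\le r\}\subset\pi_N(F_r).
\end{equation}
Indeed, otherwise a subsequence of counterexamples $g_N$ converges to some
$u\in F_r$. The elements $\pi_N(u)^{-1}g_N$ are then nontrivial and tend to
the identity. This is impossible, since the geometric limit is discrete.

Choose a Margulis constant $\delta>0$ that is smaller than the length of the
shortest closed geodesic of $X$ and satisfies $F_\delta=\{1\}$. Call a point
of $\HH^3$ \emph{thin} if a nontrivial element of $G_N$ moves it by less than
$\delta$, and \emph{thick} otherwise. By \eqref{ball}, $o$ is thick for large
$N$. The thin components are horoballs and tubes. The stabilizer of a
component determines it, and is the centralizer of each of its nontrivial
elements.

Let $Q_K$ and $Q_C$ be the centralizers of $a$ and $ab$ in $G_N$. The first is
the peripheral subgroup $\pi_N(P_K)$. The second is loxodromic, since
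$\tr\rho_{\zeta_0}(ab)=2+\zeta_0$ is not real. Fix a basis of
$P_K\cong\Z^2$, and let $\|\cdot\|$ be the associated $\ell^1$-norm.

\begin{Lemma}\label{uniform}
There are constants $D,c>0$ and a finite set $F\subset\Pi$ such that the
following hold for all large $N$.
\begin{roster}
\item Every thick point is within distance $D$ of the orbit $G_No$.
\item Every $g\in G_N$ with $d(o,go)\le2D+1$ lies in $\pi_N(F)$.
\item Every thin component within distance $D+1$ of $o$ has stabilizer
$\pi_N(v)\,Q\,\pi_N(v)^{-1}$ for some $v\in F$ and $Q\in\{Q_K,Q_C\}$.
\item For $p\in P_K$ we have
$2\sinh\bigl(\frac12d(o,\pi_N(p)o)\bigr)\ge c\,\|p\|$.
\end{roster}
\end{Lemma}

\begin{proof}
(i) The thick part of $\HH^3/G_N$ is connected. By the volume bound, it is
covered by a bounded number of $\delta$-balls. So its diameter is bounded.

(ii) This is \eqref{ball}.

(iii) Such a component $U$ has a boundary point within $D+1$ of $o$. Some
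nontrivial element stabilizing $U$ moves this point by $\delta$. By
\eqref{ball}, that element is $\pi_N(u)$ with $u\in F_{2D+2+\delta}$. Its
translation length is at most $\delta$. There are finitely many possible $u$,
and $\pi_N(u)\to u$. Hence for large $N$ the choice of $\delta$ forces $u$ to
be parabolic. Thus $u\in vPv^{-1}$ with $P\in\{P_K,P_C\}$ and with $v$ in a
fixed finite set, which we add to $F$. The stabilizer of $U$ is the
centralizer of $\pi_N(u)$, so it contains the abelian group $\pi_N(vPv^{-1})$.
It therefore contains the conjugate of $a$ or of $ab$ by $\pi_N(v)$, and it is
the centralizer of that element.

(iv) The left side is the length of the Euclidean translation by which
$\pi_N(p)$ acts on the horosphere through $o$. Its square is a quadratic form
on $P_K$. These forms converge to the corresponding form for $\Pi$, which is
positive definite.
\end{proof}

\subsection{Following a closed geodesic}

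\begin{proof}[Proof of Theorem \ref{domination}]
Let $g\in G_N$ be loxodromic, and put $\ell=\ell_{\zeta_0}(g)>0$. The lower
bounds imposed on $N$ below do not depend on $g$.

Suppose first that the axis of $g$ has no thick point. Then it lies in one
thin component, which $g$ stabilizes. Boundary points of thin components are
thick. So Lemma \ref{uniform} (i) and (iii) show that $g$ is conjugate into
$Q_C$. By \eqref{tiny}, $\ell_{\zeta_1}(g)=0<\ell$.

Otherwise, choose a thick point $y_0$ on the axis. Going in the direction of
translation, let $y_{i+1}$ be the first thick point at distance at least $1$
beyond $y_i$. Thick points recur with period $\ell$, so
\[
1\le d_i\le1+\ell,\qquad\text{where }d_i=d(y_i,y_{i+1}).
\]
Choose $g_i\in G_N$ with $d(y_i,g_io)\le D$, and put $f_i=g_i^{-1}g_{i+1}$.
Then $d(o,f_io)\le d_i+2D$.

\begin{Claim}\label{step}
For large $N$ we have $|f_i|_\tau\le d_i-\frac12$ for every $i$.
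\end{Claim}

\begin{proof}[Proof of Claim]
All constants in this proof are independent of $N$, $g$ and $i$. If $d_i=1$,
then $f_i\in\pi_N(F)$ by Lemma \ref{uniform} (ii). So $|f_i|_\tau=O(s)$ by
\eqref{tinyPi}, which is enough.

If $d_i>1$, the point at distance $1$ beyond $y_i$ lies in a thin component
$U$, and $y_{i+1}\in\partial U$. Both $g_i^{-1}U$ and $g_{i+1}^{-1}U$ are
within $D+1$ of $o$. Apply Lemma \ref{uniform} (iii) to each. Since $Q_K$ and
$Q_C$ are not conjugate, the same group $Q$ occurs for both. Hence
\[
g_i^{-1}U=\pi_N(v)U_0,\qquad g_{i+1}^{-1}U=\pi_N(v')U_0\qquad(v,v'\in F),
\]
where $U_0$ is the thin component with stabilizer $Q$. It follows that
\[
f_i=\pi_N(v)\,h\,\pi_N(v')^{-1}\quad\text{with }h\in Q,
\qquad |f_i|_\tau\le|h|_\tau+O(s).
\]
If $Q=Q_C$, then $|h|_\tau=0$ by \eqref{tiny}, and we are done.

Suppose that $Q=Q_K$, and write $h=\pi_N(p)$ with $p\in P_K$. The elements of
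$\pi_N(F)$ move $o$ by bounded amounts, so $d(o,ho)\le d_i+O(1)$. By Lemma
\ref{uniform} (iv),
\[
\|p\|\le C_1e^{d_i/2}
\]
for a constant $C_1$. On the other hand, $\tau(Q_K)$ commutes with $\tau(a)$,
so it acts on $\HH^2$ by horizontal translations. By \eqref{tinyPi}, the two
basis elements of $P_K$ translate by $O(s)$. Hence $\tau(h)$ translates by
$O(s\|p\|)$. Since $\mathrm{Im}\,o'\to1$, there is a constant $C_2$ with
\begin{align*}
|h|_\tau&\le2\arsinh\bigl(C_2se^{d_i/2}\bigr)
\le2\log\bigl(1+2C_2se^{d_i/2}\bigr)\\
&\le d_i+2\log\bigl(e^{-1/2}+2C_2s\bigr),
\end{align*}
where the last step uses $d_i\ge1$. The final logarithmic term tends to $-1$
as $N\to\infty$. This proves the claim.
\end{proof}

Put $\kappa=1-1/(2+2\ell)<1$. Then $d_i-\frac12\le\kappa d_i$, and summing the
inequalities of Claim \ref{step} gives
\[
|g_0^{-1}g_m|_\tau\le\kappa\,d(y_0,y_m)\qquad(m\ge0).
\]
For each $k\ge1$, choose $m$ with $d(y_m,g^ky_0)\le1+\ell$. The elements
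$g^{-k}g_m$ move $o$ by bounded amounts, so they lie in a finite subset of
$G_N$. Consequently $|g^k|_\tau\le\kappa k\ell+O(1)$ as $k\to\infty$, with $N$
and $g$ fixed. Dividing by $k$, we get $\ell_{\zeta_1}(g)\le\kappa\ell<\ell$.
\end{proof}

We can now prove the results stated in the Introduction.

\begin{proof}[Proof of Theorem \ref{main}]
(i) Faithfulness is Corollary \ref{faithful}. Let $N$ be a prime large enough
for Theorem \ref{domination}. If $g$ is loxodromic, then
$\ell_{\zeta_1}(g)\ne\ell_{\zeta_0}(g)$. So $\varphi(g)$ is pseudo-Anosov by
Theorem \ref{criterion}. Every other element of $G$ commutes with a conjugate
of $a$. The braid $\alpha^2$ is a nontrivial product of Dehn twists about
disjoint essential curves, and anything commuting with it preserves this
system of curves. So the images of these other elements are reducible.

(ii) Cap the boundary of $\Sigma$ with a disk. The resulting closed surface is
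a double cover of the sphere, branched over all $N+1$ punctures. The group $G$
acts faithfully on its first homology by Corollary \ref{faithful}. The
invariant foliations of a pseudo-Anosov braid lift to foliations without
one-pronged singularities, so loxodromic elements have pseudo-Anosov images.
The image of $a$ is a nontrivial product of Dehn twists about disjoint
curves. The remaining elements are therefore reducible, as in (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{classes}]
A hyperbolic 2-bridge knot complement is commensurable with no other knot
complement, by Reid and Walsh \cite{RW08}. Knots with different determinants
$N$ have non-homeomorphic complements. So different primes in Theorem
\ref{main} give different commensurability classes. These are non-arithmetic
for $N>5$, since the figure-eight is the only arithmetic knot \cite{Re91}.

To make the volume large, let $r/q$ be the continued fraction $[2,\dots,2]$
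with $2j$ entries, where $[m_1,m_2,\dots]=1/(m_1+1/(m_2+\cdots))$. Its
denominator $q$ is odd. By Dirichlet's theorem there are arbitrarily large
primes $N=mq+r$, and for these $q/N=[m,2,\dots,2]$. The reduced alternating
diagram of $K(q/N)$ then has $2j+1$ twist regions. By Lackenby \cite{La04},
the volume is bounded below by an increasing linear function of this number.
\end{proof}

\subsection{Note on related work}
Kent and Leininger \cite{KL24} also obtain their representation from a moving
configuration of points. Theirs has three points on a torus, and they analyze
reducible elements by forgetting one point at a time. Here that step is
replaced by Theorem \ref{criterion}.

The block matrices in \S\ref{homology} come from the homological side of
Thurston's construction with two multitwists \cite{Th88}. The expression of
the Riley polynomial as a continuant in the signs $\eps_i$ can be found in
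March\'e \cite[\S3.3]{Ma23}. Recognizing pseudo-Anosov maps from their action
on homology goes back to Casson and Bleiler \cite{CB88}. Their criterion needs
an irreducible characteristic polynomial, whereas Theorem \ref{criterion}
assumes nothing about the factorization of $R$. Lemma \ref{circulant} is a
variant of a standard fact in graph theory: a circulant graph of prime order
with a nontrivial module is complete or empty. It is the only place where $N$
has to be prime.

Strict inequalities between the length spectra of two representations, as in
Theorem \ref{domination}, are known as domination. They have been studied for
surface groups, for example in \cite{GKW15}.

\end{document}
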